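\documentclass[12pt]{amsart}
\usepackage{amssymb,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\title[Parabolic SPDE with bounded measurable gradient noise]{Stochastic parabolic equations with bounded measurable gradient noise: well-posedness, maximal regularity and H\"older continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

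\begin{document}

\begin{abstract}
We consider linear parabolic SPDE in divergence form with gradient noise, all coefficients being only bounded and measurable. We prove well-posedness and maximal regularity in the tent spaces $T^p$, $1<p<\infty$, under a parabolicity condition with constant $\max(1,p-1)/2$. Neither this constant nor the range of $p$ can be improved. For divergence free noise, the classical constant $1/2$ suffices for all $p$. This extends a theorem of Auscher and Portal on additive noise. Under the classical condition alone, we also prove that solutions with sufficiently integrable data are H\"older continuous at positive times, with a deterministic exponent and with moment bounds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Cauchy problem on $\R_+\times\R^n$
\begin{equation}\label{spde}
\begin{cases}
dU=\div(a\nabla U+F)\,dt+(b\nabla U+g)\,dW,\\
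U(0)=\psi .
\end{cases}
\end{equation}
Here $W$ is a cylindrical Brownian motion on a real separable Hilbert space $H$, relative to a filtration $(\cF_t)$ satisfying the usual conditions. The coefficients $a(\omega,t,x)\in\mathcal L(\R^n)$ and $b(\omega,t,x)\in\mathcal L(\R^n,H)$ are adapted, with $|a|+|b|^2\le\Lambda$. No symmetry or regularity is assumed. For $\kappa\ge0$, we say that $(P_\kappa)$ holds if, for some $\lambda>0$ and almost every $(\omega,t,x)$,
\begin{equation}\tag{$P_\kappa$}
a\xi\cdot\xi-\tfrac\kappa2|b\xi|^2\ge\lambda|\xi|^2\qquad\forall\xi\in\R^n .
\end{equation}
Thus $(P_1)$ is the classical stochastic parabolicity condition. We write $\div b=0$ if, for almost every $(\omega,t)$, $\int b\nabla\varphi\,dx=0$ for all $\varphi\in C_c^\infty(\R^n)$.

\subsection{Square function spaces}
The conical square function and the non-tangential maximal function are
\[
\cA f(x)=\Big(\int_0^\infty\fint_{B(x,\sqrt t)}|f|^2\,dy\,dt\Big)^{1/2},\qquad
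\cN f(x)=\sup_{t>0}\Big(\fint_{B(x,\sqrt t)}|f|^2\,dy\Big)^{1/2}.
\]
The tent space $T^p$ of \cite{CMS} is defined by $\|f\|_{T^p}=\|\cA f\|_{L^p}<\infty$.

After work in weighted tent spaces \cite{ANP,PV}, Auscher and Portal \cite{AP} proved that, when $b=0$ and $1<p<\infty$, Problem \eqref{spde} has a unique solution with $\nabla U\in L^p(\Omega;T^p)$. The deterministic part of their theory has since been extended to complex coefficients and to larger scales of spaces by Hou \cite{Hou} and by Auscher, Hou, Lorist and Ros\'en \cite{AHLR}.

The method of \cite{AP} is to subtract a solution of the stochastic heat equation and then argue path by path. It does not apply when $b\ne0$, because $b\nabla U\,dW$ has the same order as the diffusion and is not small. For such noise, the maximal regularity results that we know either require regularity in $x$ \cite{K99,PV,AV} or concern exponents close to $2$ \cite{BeV}.

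\subsection{Well-posedness}
Our main result is Theorem \ref{main}. Let $1<p<\infty$, and assume
\begin{equation}\label{hyp}
\text{either}\quad (P_{\max(1,p-1)}),\qquad\text{or}\quad (P_1)\ \text{and}\ \div b=0 .
\end{equation}
Then Problem \eqref{spde} has a unique solution with $\nabla U\in L^p(\Omega;T^p)$, and
\begin{equation}\label{est}
\E\|\cN U\|_{L^p}^p+\E\|\nabla U\|_{T^p}^p\lesssim \E\|\psi\|_{L^p}^p+\E\|F\|_{T^p}^p+\E\|g\|_{T^p}^p .
\end{equation}
For $b=0$ we recover the well-posedness theorem of \cite{AP}. Even there, the bound on $\cN U$ is an improvement, and it gives continuous paths in $L_{\loc}^{\min(p,2)}$.

One would like \eqref{est} to hold for all $p$ under $(P_1)$ alone. This is false for every $p>2$. Theorem \ref{sharp} shows that $\max(1,p-1)$ is the best constant for each $p$ and in each dimension, and that the range $1<p<\infty$ is maximal. The constant $p-1$ is known to be sufficient for $p$-th moments in the $L^2$ theory \cite{GHV}, and conditions depending on $p$ are known to be necessary for nonlocal noise \cite{BV} and for systems \cite{DLZ}. Our example is a real scalar equation, for which $(P_1)$ suffices in Krylov's $L^p$ theory when the coefficients are smooth \cite{K99}.

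\subsection{Regularity}
When $b=0$, H\"older continuity can be reduced to the De Giorgi--Nash theorem \cite{HWW}. For bounded measurable $b$, Dareiotis and Gerencs\'er proved boundedness \cite{DG1}, and almost sure continuity at each fixed point \cite{DG2}. Agresti, Sauerbrey and Veraar \cite{ASV} obtained H\"older continuity, with a random exponent, when $b$ is $C^{3+\delta}$ in space. They list three open problems: rough noise, a uniform exponent, and moment bounds. Theorem \ref{holder} answers all three at positive times. Under $(P_1)$ alone, and for all large $q$, data in $L^q$ give
\[
\E\|U\|_{C^{1/q}(\mathsf K)}^q<\infty\qquad\text{for every compact }\mathsf K\subset(0,\infty)\times\R^n .
\]
We do not determine the smallest admissible $q$.

\subsection{Summary}
We use no propagators or kernel bounds for \eqref{spde}. The proofs apply It\^o's formula to suitable functionals.
\begin{itemize}
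\item For $p<2$, we use $(U^2+h^2)^{p/2}$, where $h$ is an adapted supersolution of the heat equation built from the square function of the data. This adapts Stein's proof of the Littlewood--Paley inequality \cite[Chap.~IV]{St} to equations with sources.
\item For $p>2$, we use $(e^{Kt\Delta}U^2)^{p/2}$ with $K$ large, in the spirit of heat flow monotonicity \cite{BB}. When $\div b=0$, we use instead a cancellation in the martingale term, as in \cite{GHV}, and sum it over all scales.
\item For H\"older continuity, we measure oscillation in $L^q$ and exploit that the energy estimate for $|U|^q$ is uniform in $q$. This is combined with Moser's logarithmic estimate \cite{Mo}, already used for SPDE in \cite{DG2}.
\end{itemize}

\emph{Notation.} Adapted means progressively measurable, jointly with $x$. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega\times\R^n)$, and $M$ for the Hardy--Littlewood maximal operator in $x$. Throughout,
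\[
G=a\nabla U+F,\qquad\gamma=b\nabla U+g,\qquad \Xi=(|F|^2+|g|^2)^{1/2}.
\]
Data are real; complex data are treated by taking real and imaginary parts.

\section{Review on energy solutions and tent spaces}

\subsection{Energy solutions}
\begin{defn}
A \emph{weak solution} of \eqref{spde} is an adapted function $U$ with the following two properties. Almost surely, $U\in L^1((0,T)\times B)$ and $\nabla U\in L^1(B;L^2(0,T))$ for all $T$ and all balls $B$. For each $\varphi\in C_c^\infty(\R^n)$ and almost every $(\omega,t)$,
\[
\langle U(t),\varphi\rangle=\langle\psi,\varphi\rangle-\int_0^t\langle G,\nabla\varphi\rangle\,ds+\int_0^t\langle\gamma,\varphi\rangle\,dW .
\]
\end{defn}

Assume $(P_1)$, and let $\rho>0$ be bounded and Lipschitz with $|\nabla\rho|\lesssim\rho$. Suppose that $\psi\in L^2(\rho)$ and $\Xi\in L^2(0,T;L^2(\rho))$ almost surely, for all $T$. By the variational theory \cite{KR}, there is a unique weak solution with paths in $L^2(0,T;H^1(\rho))$ for all $T$, and it is continuous in $L^2(\rho)$. We call it the \emph{energy solution}.

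Let $u=(u^i)$ have this regularity, with $du^i=(\div G^i+f^i)\,dt+\gamma^i\,dW$ and $G^i,f^i,\gamma^i\in L^2(0,T;L^2(\rho))$. If $\Phi\in C^2$ has bounded second derivatives, It\^o's formula reads
\begin{equation}\label{ito}
d\Phi(u)=\big[\div(\Phi_iG^i)+\Phi_if^i-\Phi_{ij}(G^i\cdot\nabla u^j-\tfrac12\gamma^i\cdot\gamma^j)\big]dt+\Phi_i\gamma^i\,dW .
\end{equation}
It follows from the classical formula by mollifying in $x$; see \cite{K13}. It can be tested against any Lipschitz function of $(t,x)$ for which all the terms are integrable. We combine it with the following consequence of $(P_\kappa)$:
\begin{equation}\label{coer}
2G\cdot\nabla U-\kappa|\gamma|^2\ge\lambda|\nabla U|^2-C\Xi^2 .
\end{equation}

\begin{lem}\label{energy}
Assume $(P_1)$, $|\nabla\rho|\le2\rho$ and $2\le q<\infty$. For an energy solution $U$, set $X_t=\int\rho|U(t)|^q$ and $Y_t=\int\rho\,|\nabla(|U(t)|^{q/2})|^2$.
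\begin{enumerate}
\item[(i)] We have $\sup_{t\le T}\E X_t\le C_{q,T}\,\E\big(X_0+\int_0^T\!\int\rho\,\Xi^q\big)$. If $q=2$, the same bound holds for $\E\sup_{t\le T}X_t+\E\int_0^TY$.
\item[(ii)] There are $\beta,C>0$, depending on $\lambda,\Lambda$ but not on $q$, such that if $\Xi=0$ and $t\le1$, then
\[
\E X_t+\E\int_0^1Y\le C\,\E X_0,\qquad \E X_t^{1+\beta}\le C\,\E X_0^{1+\beta}.
\]
\item[(iii)] If $u$ is as in \eqref{ito}, with $du=(\div a\nabla u-f)\,dt+b\nabla u\,dW$, $f\ge0$ and $u(0)\le0$, then $u\le0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Phi\in C^2$ equal $|u|^q$ on $[-L,L]$ and be quadratic on each side of this interval. Then $\Phi'^2\le2\Phi\Phi''$. Put $\tilde X=\int\rho\Phi(U)$ and $\tilde Y=\int\rho\Phi''(U)|\nabla U|^2$. By \eqref{ito}, \eqref{coer} and Young's inequality,
\begin{equation}\label{basic}
d\tilde X\le\Big(C\tilde X-c\tilde Y+C\int\rho\Phi''(U)\Xi^2\Big)dt+\Big(\int\rho\Phi'(U)\gamma\Big)dW,
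\end{equation}
where $c,C$ depend only on $\lambda,\Lambda$. Since $\Phi''\Xi^2\le C_q(\Phi+\Xi^q)$, (i) follows by stopping, Gronwall's lemma and $L\to\infty$. For the supremum, use the Burkholder--Davis--Gundy (BDG) inequality.

If $\Xi=0$, the martingale in \eqref{basic} has bracket at most $2\Lambda\tilde X\tilde Y\,dt$. For $\beta=c/\Lambda$, the drift of $\tilde X^{1+\beta}$ is therefore at most $C\tilde X^{1+\beta}$. As $q^2/4\le q(q-1)$, we obtain (ii). For (iii), run the same computation with $\Phi(u_+)$ and $q=3$.
\end{proof}

\subsection{Square functions and martingales}
For $K\ge1$, define $\cA_K$ like $\cA$, with the balls $B(x,\sqrt{Kt})$. We use four facts, for $1<p<\infty$.
\begin{enumerate}
\item[(T1)] $\|\cA_Kf\|_{L^p}\lesssim K^{C}\|f\|_{T^p}$ \cite{A}. Hence the $L^p$ norm of $(\int_0^\infty e^{Kt\Delta}|f(t)|^2dt)^{1/2}$ is equivalent to $\|f\|_{T^p}$.
\item[(T2)] If $p>2$, then, with a constant independent of $K$,
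\[
\|\cA_Kf\|_{L^p}\lesssim\Big\|\sup_{R>0}\Big(\int_0^{R^2/K}\fint_{B(\cdot,R)}|f|^2\Big)^{1/2}\Big\|_{L^p}.
\]
This is \cite[Thm.~3]{CMS} after a dilation in $t$.
\item[(T3)] If $p\le2$, then $T^p\subset L^p(\R^n;L^2(\R_+))$ \cite{AHM}. Also $T^p\subset L^2((\eps,\infty)\times\R^n)$, because $\cA(1_{t>\eps}f)(x)\lesssim\cA_4f(x')$ when $|x-x'|^2<\eps$. If $p\ge2$, then $T^p\subset L^2(0,T;L^2(e^{-|x|}))$ by Fubini's theorem and H\"older's inequality.
\item[(T4)] $\|\nabla e^{t\Delta}\psi\|_{T^p}+\|\cN(e^{t\Delta}\psi)\|_{L^p}\lesssim\|\psi\|_{L^p}$, by Littlewood--Paley theory and the maximal theorem.
\end{enumerate}

Lenglart's inequality \cite[Prop.~IV.4.7]{RY} concerns continuous adapted processes $X,A\ge0$ starting at $0$, with $A$ nondecreasing. If $\E X_\tau\le\E A_\tau$ for all bounded stopping times, then $\E\sup X^r\le C_r\E A_\infty^r$ for $0<r<1$. Consequently, continuous local martingales starting at $0$ satisfy
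\begin{equation}\label{bdg}
\E\sup_{k,t}|\cM_t^k|^r\lesssim_r\E\Big(\sum_k\langle\cM^k\rangle_\infty^2\Big)^{r/4},\qquad 0<r<\infty .
\end{equation}
Indeed, for $r\ge4$ this is BDG applied to each term, and for $r<4$ it follows from the case $r=4$ and Lenglart's inequality.

Fix an even $\eta\in C_c^\infty(B(0,2))$ with $\eta\ge0$, $\int\eta=1$ and $\inf_{B(0,1)}\eta>0$. Let $\eta_t=t^{-n/2}\eta(\cdot/\sqrt t)$, and define the smaller square function
\[
\cB f(x)=\Big(\int_0^\infty\Big(\fint_{B(x,2\sqrt t)}|f(t)|\Big)^2dt\Big)^{1/2}.
\]
For $1<q<\infty$, (T1) and the Fefferman--Stein vector-valued maximal inequality give
\begin{equation}\label{B}
\|\cB f\|_q\lesssim\min\Big(\|\cA f\|_q,\ \Big\|\Big(\int|f|^2dt\Big)^{1/2}\Big\|_q\Big).
\end{equation}
The next lemma is proved in the Appendix.

\begin{lem}\label{max}
Let $1<q<\infty$ and let $\sigma$ be a bounded stopping time. Suppose that $u$ is adapted, continuous in $L^1_{\loc}$, and vanishes for small $t$. Suppose also that $du=(\div J+f)\,dt+\vartheta\,dW$ on $[0,\sigma]$, with $f$ locally integrable. Then
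\[
\Big\|\sup_{t\le\sigma}\Big|\eta_t*u(t)-\int_0^t\eta_s*f(s)\,ds\Big|\Big\|_q\lesssim\big\|\cB\big(1_{t\le\sigma}(|\nabla u|+|J|+|\vartheta|)\big)\big\|_q .
\]
\end{lem}

\section{Maximal regularity in tent spaces}\label{sec3}

In this section $\psi=0$, and $F,g$ are adapted, bounded, and supported in a fixed compact subset of $(0,\infty)\times\R^n$. We let $U$ be the energy solution and put $\cD=\|\cA\Xi\|_p$. We prove
\begin{equation}\label{apriori}
\|\cN U\|_p+\|\cA\nabla U\|_p\le C(n,p,\lambda,\Lambda)\,\cD
\end{equation}
in three cases.

\begin{thm}\label{t1}
If $1<p\le2$ and $(P_1)$ holds, then \eqref{apriori} holds.
\end{thm}

\begin{thm}\label{t2}
If $2<p<\infty$ and $(P_{p-1})$ holds, then \eqref{apriori} holds.
\end{thm}

\begin{thm}\label{t3}
If $2<p<\infty$, $(P_1)$ holds and $\div b=0$, then \eqref{apriori} holds.
\end{thm}

We first arrange that the quantities to be absorbed are finite. Let
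\[
\sigma=L\wedge\inf\Big\{t:\|U(t)\|_{L^2}^2+\int_0^t\|\nabla U\|_{L^2}^2\ge L\Big\}.
\]
\emph{For the rest of the section, all integrals and suprema in time that involve $U$ are restricted to $t\le\sigma$.} Constants will not depend on $L$, so we may let $L\to\infty$ at the end. The function
\[
Q(x)=\sup_t\int e^{-|x-y|}U^2\,dy+\iint e^{-|x-y|}|\nabla U|^2\,dy\,dt
\]
is at most $2L$, and $\E Q(x)\le C_{L,F,g}\,e^{-|x|}$ by Lemma \ref{energy}(i). Hence $\|Q\|_r<\infty$ for all $r>0$. Since $U=0$ for small $t$, each quadratic functional of $U$ below is at most a multiple of $Q$, or of $MQ$ in the proof of Theorem \ref{t3}.

\begin{lem}\label{compare}
Assume $(P_1)$.
\begin{enumerate}
\item[(i)] If $1<p<\infty$, then $\|\cN U\|_p\lesssim\|\cA\nabla U\|_p+\cD$.
\item[(ii)] If $1<p<2$, then $\|\cA\nabla U\|_p\lesssim\|\cB\nabla U\|_p+\cD$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $x$, and write $\rho(t,y)=\eta_t(x-y)$ and $B_t=B(x,2\sqrt t)$. Let $m_t=\int\rho U$ and $V_t=\int\rho(U-m_t)^2$. Since $\int\partial_t\rho=0$, It\^o's formula gives
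\begin{multline*}
dV=\Big[\int\partial_t\rho\,(U-m)^2-2\int(U-m)G\cdot\nabla\rho\\
-\int\rho(2G\cdot\nabla U-|\gamma|^2)-\Big|\int\rho\gamma\Big|^2\Big]dt+d\cM,
\end{multline*}
where $d\cM=2\big(\int\rho(U-m)\gamma\big)dW$. By Rellich's theorem and the $L^1$ Poincar\'e inequality, for every $\delta>0$,
\[
\frac1t\fint_{B_t}(U-m)^2\le\delta\fint_{B_t}|\nabla U|^2+C_\delta\Big(\fint_{B_t}|\nabla U|\Big)^2 .
\]
Using also \eqref{coer} and $|\nabla\eta|^2\lesssim\eta$, we get
\begin{equation}\label{var}
V_t+\frac\lambda2\int_0^t\!\int\rho|\nabla U|^2\le\cM_t+C\int_0^t\Big[\fint_{B_s}(\delta|\nabla U|^2+\Xi^2)+C_\delta\Big(\fint_{B_s}|\nabla U|\Big)^2\Big]ds .
\end{equation}

For (ii), apply Lenglart's inequality with exponent $p/2$, integrate in $x$, and use (T1). The term containing $\delta$ is absorbed when $\delta$ is small.

For (i), take $\delta=1$ and set $R=\|\cA\nabla U\|_p+\cD$. Since $\langle\cM\rangle\le4\sup V\iint\rho|\gamma|^2$, BDG gives
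\[
\|\sup V\|_{p/2}\lesssim R^2+R\,\|\sup V\|_{p/2}^{1/2}.
\]
Thus $\|\sup V\|_{p/2}\lesssim R^2$. Lemma \ref{max} and \eqref{B} give $\|\sup|m|\|_p\lesssim R$. Finally $(\cN U)^2\lesssim\sup m^2+\sup V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
For $p=2$, use the It\^o formula for $\int U^2$, \eqref{coer} and Lemma \ref{compare}(i). Let now $p<2$.

\emph{Step 1: A supersolution.} For $\eps>0$, define
\[
S_t=\Big(\eps^2+\int_0^te^{s\Delta}\Xi(s)^2\,ds\Big)^{1/2},\qquad h(t)=e^{t\Delta}S_t,\qquad \cG=(S_\infty^2-\eps^2)^{1/2}.
\]
Then $\|\cG\|_p\lesssim\cD$ by (T1). The function $h\ge\eps$ is adapted and solves $\partial_th=\Delta h+f$, where $f=e^{t\Delta}\partial_tS_t\ge0$. For $t\le L$, the functions $h-\eps$, $\nabla h$ and $f$ have Gaussian decay in $x$.

By Jensen's inequality, $h^{p-2}\le e^{t\Delta}(S_t^{p-2})$. Hence, path by path,
\begin{equation}\label{h1}
\iint h^{p-2}\Xi^2\le\iint S_t^{p-2}\partial_t(S_t^2)=\frac2p\int(S_\infty^p-\eps^p)\le\frac2p\int\cG^p .
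\end{equation}
Similarly, $e^{t\Delta}(h^{p-1})\le(e^{2t\Delta}S_t)^{p-1}\le(\eps+M\cG)^{p-1}$. As $S_\infty-\eps\le\min(\cG,\cG^2/\eps)$,
\begin{equation}\label{h2}
\iint h^{p-1}f\le\int(\eps+M\cG)^{p-1}(S_\infty-\eps)\lesssim\int(M\cG)^p .
\end{equation}

\emph{Step 2: A weighted gradient bound.} Let $\Theta=(U^2+h^2)^{1/2}$ and $\Psi=\Theta^p$. The Hessian of $\Psi$ in $(U,h)$ has eigenvalues $p\Theta^{p-2}$ and $p(p-1)\Theta^{p-2}$. Apply \eqref{ito} to $\Phi=\Psi+Kh^p-(1+K)\eps^p$, which is nonnegative and vanishes at $t=0$. Up to a divergence, the drift is
\[
\Phi_hf-\Psi_{UU}(G\cdot\nabla U-\tfrac12|\gamma|^2)-\Psi_{Uh}(G+\nabla U)\cdot\nabla h-\big(\Psi_{hh}+Kp(p-1)h^{p-2}\big)|\nabla h|^2 .
\]
Use \eqref{coer}, Young's inequality and $\Theta^{p-2}\le h^{p-2}$. For $K$ large, this is at most
\[
-c\,\Theta^{p-2}|\nabla U|^2+Ch^{p-2}\Xi^2+Ch^{p-1}f .
\]
Integrating, and using \eqref{h1} and \eqref{h2}, we obtain $\E\iint\Theta^{p-2}|\nabla U|^2\lesssim\cD^p$.

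\emph{Step 3: Conclusion.} Put $w=M(\cN U)+M\cG$. The average of $\Theta(t)$ on $B=B(x,2\sqrt t)$ is at most $C(\eps+w(x))$. Since $0<2-p<1$, the Cauchy--Schwarz and Jensen inequalities give
\[
\Big(\fint_B|\nabla U|\Big)^2\lesssim(\eps+w(x))^{2-p}\fint_B\Theta^{p-2}|\nabla U|^2 .
\]
Thus $\E\int(\eps+w)^{p-2}(\cB\nabla U)^2\lesssim\cD^p$. Let $\eps\to0$ and apply H\"older's inequality:
\[
\|\cB\nabla U\|_p\lesssim\cD^{p/2}\|w\|_p^{1-p/2}\lesssim\cD^{p/2}(\|\cN U\|_p+\cD)^{1-p/2}.
\]
By Lemma \ref{compare}, $\|\cN U\|_p+\|\cA\nabla U\|_p\lesssim\|\cB\nabla U\|_p+\cD$. These two inequalities imply \eqref{apriori}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $r=p/2>1$ and $P_t=e^{Kt\Delta}$. Put
\[
X=P_t(U^2),\qquad D=P_t|\nabla U|^2,\qquad E=P_t(\Xi^2),\qquad X^*=\sup_tX .
\]
By (T1), $\|\int E\,dt\|_r\lesssim\cD^2$. Here constants may depend on $K$, which is fixed in Step 1.

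\emph{Step 1: Powers of $X$.} With $J=K\nabla X+2P_t(UG)$, formula \eqref{ito} gives, for each $x$,
\[
dX=\big[\div J-P_t(2G\cdot\nabla U-|\gamma|^2)\big]dt+2P_t(U\gamma)\,dW .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{flux}
|\nabla X|+|J|+|P_t(U\gamma)|\lesssim X^{1/2}(D+E)^{1/2}.
\end{equation}
Let $1\le\theta\le r$. Apply It\^o's formula to $(\eps+X)^\theta$ and let $\eps\to0$, using \eqref{flux}. This gives
\begin{equation}\label{Xtheta}
dX^\theta=\big[\div(\theta X^{\theta-1}J)+f_\theta\big]dt+2\theta X^{\theta-1}P_t(U\gamma)\,dW,
\end{equation}
where
\[
f_\theta=-\theta X^{\theta-1}P_t(2G\cdot\nabla U-|\gamma|^2)+\theta(\theta-1)X^{\theta-2}\big(2|P_t(U\gamma)|^2-\nabla X\cdot J\big).
\]
We have $|P_t(U\gamma)|^2\le XP_t|\gamma|^2$ and $-\nabla X\cdot J\le K^{-1}|P_t(UG)|^2\le K^{-1}XP_t|G|^2$. Since $2\theta-1\le p-1$, \eqref{coer} allows us to fix $K$ so large that
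\begin{equation}\label{ftheta}
\begin{split}
f_\theta&\le-\theta X^{\theta-1}P_t\Big(2G\cdot\nabla U-(2\theta-1)|\gamma|^2-\frac{\theta-1}K|G|^2\Big)\\
&\le X^{\theta-1}\Big(-\frac\lambda2D+CE\Big).
\end{split}
\end{equation}

\emph{Step 2: The exponent $\theta=r$.} Integrate \eqref{Xtheta} in $x$ and take expectations. This is legitimate because $X$ is bounded up to time $\sigma$. We get
\[
I:=\E\iint X^{r-1}(D+E)\lesssim\E\iint X^{r-1}E\lesssim\|X^*\|_r^{r-1}\cD^2 .
\]

\emph{Step 3: The exponent $\theta=(r+1)/2$.} As $\eta$ is even, the kernel of $P_t$ is at most a constant times its convolution with $\eta_t$. Hence $X^\theta\lesssim\eta_t*X^\theta$ and $D\lesssim\eta_t*D$. Also, by duality and the maximal theorem, $\|\int\eta_s*f(s)\,ds\|_q\lesssim\|\int|f|\,ds\|_q$ for $1<q<\infty$.

Apply Lemma \ref{max} to \eqref{Xtheta} with $q=r/\theta$, and use \eqref{B}, \eqref{flux} and \eqref{ftheta}. Since $2\theta-1=r$ and $\frac1q=\frac1{2r}+\frac12$,
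\begin{align*}
\|X^*\|_r^\theta&\lesssim\Big\|\Big(\int X^{r}(D+E)\,dt\Big)^{1/2}\Big\|_q+\Big\|\int X^{\theta-1}E\,dt\Big\|_q\\
&\lesssim\|X^*\|_r^{1/2}I^{1/2}+\|X^*\|_r^{\theta-1}\cD^2
\lesssim\|X^*\|_r^{\theta-1/2}\cD+\|X^*\|_r^{\theta-1}\cD^2 .
\end{align*}
Therefore $\|X^*\|_r\lesssim\cD^2$.

\emph{Step 4: The exponent $\theta=1$.} Apply Lemma \ref{max} with $q=r$. Since $X\ge0$ and $\frac\lambda2D\le CE-f_1$, we get
\[
\Big\|\int D\,dt\Big\|_r\lesssim\cD^2+\|X^*\|_r^{1/2}\Big\|\int(D+E)\,dt\Big\|_r^{1/2}.
\]
Hence $\|\int D\,dt\|_r\lesssim\cD^2$. As $(\cN U)^2\lesssim X^*$ and $(\cA\nabla U)^2\lesssim\int D\,dt$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $r=p/2$ and let $K\ge1$ be large. In this proof, only the constants written $C_K$ depend on $K$. For $k\in\mathbb Z$, set
\[
\rho_k(y)=2^{-kn}e^{-2^{-k}|y|},\qquad t_k=4^k/K,\qquad Y^k=\rho_k*U^2,\qquad D^k=\rho_k*|\nabla U|^2 .
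\]
Processes with index $k$ are stopped at $t_k$. Let $Z=\sup_k\big(\sup_tY^k+\int_0^{t_k}D^k\big)$.

\emph{Step 1: Deterministic bounds.} By (T2), $\|\cA_K\nabla U\|_p^2\lesssim\|Z\|_r$. For $t\le t_k$, the weight $\rho_k$ is essentially constant on balls of radius $\sqrt{Kt}$. So
\[
\rho_k*|f(t)|^2\lesssim\rho_k*\fint_{B(\cdot,\sqrt{Kt})}|f(t)|^2 .
\]
It follows that $\int_0^{t_k}\rho_k*|f|^2\,dt\lesssim M((\cA_Kf)^2)$. It also follows that
\[
\Sigma f:=\sum_k\int_0^{t_k}(t/t_k)^{1/2}\rho_k*|f(t)|^2\,dt
\]
satisfies $\int w\,\Sigma f\lesssim\int(\cA_Kf)^2Mw$ for $w\ge0$. By duality,
\begin{equation}\label{Sigma}
\|\Sigma f\|_r\lesssim\|\cA_Kf\|_p^2 .
\end{equation}

\emph{Step 2: The energy inequality.} Rescale \eqref{basic} with $q=2$. The term $C4^{-k}\int Y^k$ is at most $CZ/K$, and is absorbed for large $K$. Therefore
\[
Z\lesssim M((\cA_K\Xi)^2)+\sup_{k,t}|\cM^k_t|+\sup_{k,t}|\tilde\cM^k_t|,
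\]
where $d\cM^k=\rho_k*(b\nabla(U^2))\,dW$ and $d\tilde\cM^k=\rho_k*(Ug)\,dW$.

\emph{Step 3: The gradient noise.} The integrand of $\cM^k$ is at most $C(Y^kD^k)^{1/2}$. Since $\div b=0$, we can also move the gradient onto $\rho_k$ and bound it by $C2^{-k}Y^k$. Multiplying these two bounds and using the Cauchy--Schwarz inequality,
\[
\langle\cM^k\rangle^2\lesssim4^{-k}Z^3\Big(\int_0^{t_k}(D^k)^{1/2}dt\Big)^2\lesssim K^{-1}Z^3\int_0^{t_k}(t/t_k)^{1/2}D^k\,dt .
\]
By \eqref{bdg} and \eqref{Sigma},
\[
\|\sup_{k,t}|\cM^k_t|\|_r\lesssim K^{-1/4}\|Z\|_r^{3/4}\|\Sigma\nabla U\|_r^{1/4}\lesssim K^{-1/4}\|Z\|_r .
\]

\emph{Step 4: The additive noise.} Let $\cR_t=\int_0^t\eta_s*(Ug)\,dW$. By the stochastic Fubini theorem, for $t\le t_k$,
\[
\tilde\cM^k_t=\rho_k*\cR_t+\cR^k_t,\qquad d\cR^k=(\rho_k-\rho_k*\eta_t)*(Ug)\,dW .
\]
The first term is at most $CM(\sup_t|\cR_t|)$, and $\langle\cR\rangle\le C_KZ(\cA_4\Xi)^2$. For the second, $|\rho_k-\rho_k*\eta_t|\lesssim2^{-k}\sqrt t\,\rho_k$, so that $\sum_k\langle\cR^k\rangle\lesssim Z\,\Sigma\Xi$. By \eqref{bdg}, \eqref{Sigma} and (T1), $\|\sup_{k,t}|\tilde\cM^k_t|\|_r\le C_K\|Z\|_r^{1/2}\cD$.

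Altogether,
\[
\|Z\|_r\le CK^{-1/4}\|Z\|_r+C_K\big(\cD^2+\|Z\|_r^{1/2}\cD\big).
\]
Fixing $K$ large gives $\|Z\|_r\le C_K\cD^2$. This proves \eqref{apriori}, since $\cA\nabla U\le C_K\cA_K\nabla U$ and $(\cN U)^2\le C_KZ$.
\end{proof}

\section{Existence and uniqueness of weak solutions}

\begin{thm}\label{main}
Let $1<p<\infty$ and assume \eqref{hyp}. Let $\psi\in L^p(\Omega\times\R^n)$ be $\cF_0$-measurable, and let $F,g\in L^p(\Omega;T^p)$ be adapted. Then Problem \eqref{spde} has a unique weak solution with $\nabla U\in L^p(\Omega;T^p)$. It has a version with paths in $C([0,\infty);L^{\min(p,2)}_{\loc})$, and \eqref{est} holds with a constant depending only on $n,p,\lambda,\Lambda$.
\end{thm}

\begin{proof}
Put $q=\min(p,2)$.

\emph{Step 1: Uniqueness.} This step uses only $(P_1)$. Let $U$ be a solution with zero data. Take $\rho=1$ if $p<2$, and $\rho=e^{-|x|}$ if $p\ge2$. Let $\|\cdot\|$ be the norm of $L^q(\Omega;L^q(\rho))$. By (T3),
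\[
v(T)=\Big\|\Big(\int_0^T|\nabla U|^2dt\Big)^{1/2}\Big\|
\]
is finite, and it tends to $0$ with $T$.

Test the equation against $\eta_T(x-\cdot)$. Minkowski's inequality and BDG give $\|\eta_T*U(t)\|\le C_Tv(T)$ for almost every $t\le T$. Moreover $\|U(t)-\eta_T*U(t)\|\le C_T\sqrt T\|\nabla U(t)\|$. By Jensen's inequality in $t$,
\begin{equation}\label{trace}
\fint_0^T\|U(t)\|^q\,dt\le C_Tv(T)^q,
\end{equation}
and $C_T$ is bounded for $T\le1$. If $p\ge2$, this shows that $U$ is an energy solution for the weight $\rho$, so $U=0$.

Let $p<2$. By \eqref{trace} and (T3), there are $\eps_j\to0$ such that $\|U(\eps_j)\|_p\to0$, the equation holds at time $\eps_j$, and $\nabla U(\eps_j)\in L^2$ almost surely. Then $U(\eps_j)\in L^2$ by the Gagliardo--Nirenberg inequality. Since $\nabla U\in L^2((\eps_j,\infty)\times\R^n)$, the equation gives $U\in C([\eps_j,\infty);H^{-1})$. Hence $U$ is an energy solution after time $\eps_j$.

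Apply \eqref{ito} to the convex function $\Phi(u)=(1+u^2)^{p/2}-1\le|u|^p$. By $(P_1)$, $\int\Phi(U)$ is a nonnegative local supermartingale. So $\E\int\Phi(U(t))\le\|U(\eps_j)\|_p^p$ for $t>\eps_j$, and $U=0$.

\emph{Step 2: Existence when $\psi=0$.} Truncate $F$ and $g$ in size and in support. This gives data as in Section \ref{sec3}, which converge in $L^p(\Omega;T^p)$ by dominated convergence. By \eqref{apriori}, their solutions form a Cauchy sequence for the norm $\|\cN U\|_p+\|\cA\nabla U\|_p$. For every ball $B$, Fubini's theorem and H\"older's inequality give
\[
\sup_{t\le T}\|u(t)\|_{L^q(B)}\le C_{T,B}\|\cN u\|_{L^p}.
\]
So the limit has continuous paths in $L^q_{\loc}$. By (T3) and BDG, we can pass to the limit in the equation.

\emph{Step 3: Initial data.} Let $U_0=e^{t\Delta}\psi$. Add to $U_0$ the solution given by Step 2 for the sources $F+(a-I)\nabla U_0$ and $g+b\nabla U_0$, and use (T4).
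\end{proof}

\begin{rem}
When $b=0$, \cite{AP} does not require $a$, $F$ or $\psi$ to be adapted. The splitting used there extends Theorem \ref{main} to that case. First let $V$ solve the problem with $a=I$ and data $(0,0,g)$. Then apply the theorem with $H=\{0\}$, a constant filtration, and data $(\psi,F+(a-I)\nabla V,0)$, and add the two solutions. Integration by parts in time identifies the sum with the pathwise weak solution of \cite{AP}.
\end{rem}

\section{Optimality of the hypotheses}

\begin{thm}\label{sharp}
Let $n\ge1$ and $H=\R$.
\begin{enumerate}
\item[(i)] If $1<p<\infty$ and $0\le\kappa<\max(1,p-1)$, there are bounded adapted $a,b$ satisfying $(P_\kappa)$ for which the conclusion of Theorem \ref{main} is false, even with the term $\cN U$ removed from \eqref{est}.
\item[(ii)] If $0<p\le1$ or $p=\infty$, the map $g\mapsto\nabla U$ is not bounded on adapted elements of $L^p(\Omega;T^p)$, even for $a=I$ and $b=0$.
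\end{enumerate}
\end{thm}

\begin{proof}
For (ii), let $u=e^{t\Delta}(e^{-|x|^2})$ and $g=1_{t<1}u$, which is in every $T^p$. The solution is $U=W_{t\wedge1}u$. Now $\cA\nabla U(x)\gtrsim|W_1||x|^{-n}$ for $|x|\ge1$, and the Carleson norm $\|\nabla U\|_{T^\infty}\gtrsim|W_1|$ is an unbounded random variable.

For (i) with $p\le2$, we use the classical example. Take $a=\alpha I$ with $\kappa<2\alpha<1$, $b\xi=1_{t<1}\xi_1$, and $F=g=0$. Let $\psi=\chi(x)\cos(kx_1)$, where $\chi\ne0$ is real and $\hat\chi\in C_c^\infty$. A solution is given by
\[
\hat U=\exp\big(i\xi_1W_{t\wedge1}+\tfrac12\xi_1^2(t\wedge1)-\alpha|\xi|^2t\big)\hat\psi .
\]
As $k\to\infty$, $\|\psi\|_{L^p}$ stays bounded, while (T3) gives $e^{ck^2}\lesssim\|\cA\nabla U\|_p<\infty$.

It remains to treat $p>2$, and we may assume $1\le\kappa<p-1$.

\emph{Step 1: A profile.} Let $L_0=\div(yy^{T}\nabla)$. On radial functions, with $s=\log|y|$,
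\[
L_0=\partial_s^2+n\partial_s,\qquad\Delta=e^{-2s}(\partial_s^2+(n-2)\partial_s).
\]
Let $\phi=e^{-ns/2}\sin^4(\alpha s)$ for $-\pi/\alpha<s<0$, and $\phi=0$ otherwise. This is a near extremal for Hardy's inequality, and $\phi\in C_c^3(\R^n)$. From $(\sin^4)''=12\sin^2\cos^2-4\sin^4$ we get
\[
L_0\phi\ge-(n^2/4+4\alpha^2)\phi,\qquad\Delta\phi\ge-C_\alpha\phi .
\]
Choose $\alpha>0$ small, and then $\lambda>0$ small, so that
\begin{equation}\label{mu}
\tfrac{\kappa-1}2L_0\phi+\lambda\Delta\phi\ge-\mu\phi\qquad\text{for some }\mu<(p-2)n^2/8 .
\end{equation}

\emph{Step 2: The coefficients.} For $j\ge1$, let $x_j=3je_1$ and let $\delta=\delta_j\in(0,1/2)$ be chosen below. Let $R=R^j$ solve
\[
dR=dW-\frac{n-1}{2R}\,dt\quad(t\ge1),\qquad R_1=\delta .
\]
Put $\tau_t=\int_1^tR^{-2}$, and let $T_j$ be the first time at which $\tau=j$, $R=1$ or $t=2$. Since $d\log R=R^{-1}dW-\frac n2R^{-2}dt$, a time change gives $R=\delta\exp(\beta_\tau-n\tau/2)$, where $\beta$ is a Brownian motion. Thus $\tau_{T_j}=j$ on the event
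\[
\Omega_j=\Big\{\delta\sup_{u\le j}e^{\beta_u-nu/2}<1,\ \ \delta^2\int_0^je^{2\beta_u-nu}du<1\Big\}.
\]
By monotone convergence, we can fix $\delta$ so small that
\begin{equation}\label{moment}
\E\big[1_{\Omega_j}e^{\frac{np}2(\beta_j-nj/2)}\big]\ge\tfrac12e^{jp(p-2)n^2/8}.
\end{equation}
With $y=(x-x_j)/R_t$, define
\[
a=\lambda I+\tfrac\kappa2yy^T,\qquad b\xi=-y\cdot\xi\qquad\text{for }1<t\le T_j,\ |y|<1 .
\]
These regions are disjoint for different $j$. Elsewhere, set $a=\lambda I$ and $b=0$. Then $a$ and $b$ are bounded and adapted, and $(P_\kappa)$ holds.

\emph{Step 3: A subsolution.} On $[1,T_j]$, let $V=e^{-\mu\tau_t}\phi(y)$. It\^o's formula gives
\[
d\phi(y)=-R^{-1}y\cdot\nabla\phi(y)\,dW+\tfrac12R^{-2}L_0\phi(y)\,dt .
\]
Hence $dV=(\div a\nabla V-f)\,dt+b\nabla V\,dW$, where, by \eqref{mu},
\[
f=R^{-2}e^{-\mu\tau}\big(\tfrac{\kappa-1}2L_0\phi+\lambda\Delta\phi+\mu\phi\big)\ge0 .
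\]
Let $\tilde U$ be the energy solution with no sources and $\tilde U(1)=V(1)$. By Lemma \ref{energy}(iii), $\tilde U\ge V\ge0$ on $[1,T_j]$.

\emph{Step 4: The data.} Let $\zeta_t=0$ for $t\le1-\delta^2$. Afterwards, let $\zeta_t=\delta^{-1}(W_t-W_{1-\delta^2})$, stopped when $|\zeta|=1$ or $t=1$. Define $U=\zeta_tV(1)$ for $t\le1$, and $U=\zeta_1\tilde U$ for $t\ge1$. This is the energy solution for $\psi=0$, $F=-\lambda1_{t<1}\nabla U$, and $g=\delta^{-1}V(1)$ while $\zeta$ is running ($g=0$ otherwise). These data are as in Section \ref{sec3}, and $\cD\lesssim\delta^{n/2}$.

The variable $\zeta_1$ is independent of $V$, and its law does not depend on $j$. Since $1\le T_j\le2$, \eqref{moment} gives
\[
\|\cN U\|_p^p\gtrsim\E\|U(T_j)\|^p_{L^2(B(x_j,1))}\gtrsim\E\|V(T_j)\|_{L^2}^p\gtrsim\delta^{np/2}e^{jp((p-2)n^2/8-\mu)} .
\]
By \eqref{mu} and Lemma \ref{compare}(i), $\|\cA\nabla U\|_p/\cD\to\infty$ as $j\to\infty$. Finally, Step 1 of the proof of Theorem \ref{main} shows that any solution with gradient in $L^p(\Omega;T^p)$ must equal $U$.
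\end{proof}

\section{H\"older continuity}

In this section we assume only $(P_1)$. Energy solutions are taken for the weight $\rho=e^{-|x|}$, so that bounded or periodic data are allowed.

\begin{thm}\label{holder}
There is $q_0=q_0(n,\lambda,\Lambda)$ with the following property. Let $q_0\le q<\infty$ and $T>0$, and suppose that
\[
\mathcal E:=\E\int\rho|\psi|^q+\E\int_0^T\!\!\int\rho\,\Xi^q<\infty .
\]
Then the energy solution of \eqref{spde} has a continuous version on $(0,T]\times\R^n$. For each compact subset $\mathsf K$ of this set,
\[
\E\|U\|_{C^{1/q}(\mathsf K)}^q\le C(n,\lambda,\Lambda,q,T,\mathsf K)\,\mathcal E .
\]
\end{thm}

If the data also satisfy the hypotheses of Theorem \ref{main}, the two solutions coincide, because the truncations used there converge in both senses.

The key point is that the $q$-th moment of the oscillation decays, in one step, by a factor that can be made as small as we like. This is what allows us to treat all points simultaneously.

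\begin{lem}\label{decay}
For each $\eps>0$ there is $q_0=q_0(n,\lambda,\Lambda,\eps)$ with the following property. If $q\ge q_0$ and $u$ is an energy solution with $F=g=0$, there is an $\cF_0$-measurable real random variable $c$ such that
\[
\E\int\rho^2|u(3/4)-c|^q\le\eps\,\E\int\rho|u(0)|^q .
\]
\end{lem}

\begin{proof}
Constants in this proof do not depend on $q$. Let $X,Y$ be as in Lemma \ref{energy}. We may assume $0<\E X_0<\infty$, and we take $c=0$ where $X_0=0$. Divide $u$ by $X_0^{1/q}$ and change the probability by the $\cF_0$-measurable density $X_0/\E X_0$. This preserves the equation and reduces us to $X_0=1$.

Let $\nu$ be the probability measure proportional to $\rho\,dx$. Multiplying $u$ by an $\cF_0$-measurable sign, we may assume that $\nu(u(0)\le0)\ge1/2$. Let $\Q=\mathbb P\otimes dt\otimes\nu$ on $\Omega\times(0,3/4)\times\R^n$.

\emph{Step 1: Uniform integrability.} We claim that, for some $\vartheta>0$ and every measurable set $S$,
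\begin{equation}\label{ui}
\E\iint_S\rho^2|u|^q\,dx\,dt\lesssim\Q(S)^\vartheta .
\end{equation}
The Sobolev inequality for $\rho^{1/2}|u|^{q/2}$ gives $\|\rho|u|^q\|_{L^\chi}\lesssim X+Y$ for some $\chi=\chi(n)>1$. So each section $S_{\omega,t}$ satisfies
\[
\int_{S_{\omega,t}}\rho^2|u|^q\lesssim\min\big(X,\ (X+Y)\,\nu(S_{\omega,t})^{1/\chi'}\big).
\]
Use the second bound where $\nu(S_{\omega,t})\le\Q(S)^{1/2}$. The remaining pairs $(\omega,t)$ have measure at most $\Q(S)^{1/2}$, and there we use the first bound and H\"older's inequality. Lemma \ref{energy}(ii) then gives \eqref{ui}.

\emph{Step 2: The solution is rarely close to $1$.} Let $\bar u$ be the solution whose initial value is $u(0)$ truncated to $[-1,1]$. Then $|\bar u|\le1$ by Lemma \ref{energy}(iii). Since $(s-1)_+\le\frac2qs^{q/2}$ for $s\ge0$, Lemma \ref{energy}(i) with exponent $2$ gives
\begin{equation}\label{close}
\int|u-\bar u|^2d\Q\lesssim q^{-2}.
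\end{equation}
Let $\ell\ge5$ and $\delta=e^{-\ell}$. Put $v=-\log(1+\delta-\bar u)\in[-\log3,\ell]$ and $m_t=\int v(t)\,d\nu$. Then $m_0\le\ell/2$. Here $\Phi''=\Phi'^2$, so \eqref{ito} gives
\[
m_t+\frac\lambda2\int_0^t\!\int|\nabla v|^2d\nu\,ds\le\frac\ell2+Ct+\int_0^t\Big(\int b\nabla v\,d\nu\Big)dW .
\]
Taking expectations gives $\int|\nabla v|^2d\Q\lesssim\ell$. It\^o's isometry then gives $\E(m_t-\ell/2)_+^2\lesssim\ell$. The log-concave measure $\nu$ satisfies a Poincar\'e inequality \cite{Bo}, so $\int(v-\ell/2)_+^2d\Q\lesssim\ell$.

Where $\bar u>1-2\delta$, we have $v\ge\ell-\log3\ge3\ell/4$. Hence $\Q(\bar u>1-2\delta)\lesssim1/\ell$. By \eqref{close}, the set $S=\{u>1-\delta\}\cup\{u<-2\}$ satisfies
\[
\Q(S)\lesssim\ell^{-1}+(q\delta)^{-2}.
\]

\emph{Step 3: The shift.} Let $A>0$, $q\ge2A/\delta$ and $c=-A/q$. Considering in turn the cases $-2\le u<c$, $c\le u\le1-\delta$, and the set $S$, on which $|u|\ge1/2$, we find
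\[
|u-c|^q\le e^{-A/2}|u|^q+(1-\delta/2)^q+e^{2A}|u|^q1_S .
\]
Now $u-c$ is a solution. Apply Lemma \ref{energy}(ii) to it with the weight $\rho^2$, starting from a time $t\in(0,3/4)$, and average over $t$. Together with \eqref{ui}, this gives
\[
\E\int\rho^2|u(3/4)-c|^q\lesssim e^{-A/2}+(1-\delta/2)^q+e^{2A}\big(\ell^{-1}+(q\delta)^{-2}\big)^\vartheta .
\]
Choose $A$ large, then $\ell$ large, and then $q_0$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
Let $N=3n+6$. Take $q_0>N+2$ from Lemma \ref{decay} with $\eps=2^{-N}$. We may assume that $\mathsf K$ is a cylinder, and by homogeneity that $\mathcal E=1$. Fix $k_0\ge0$ such that $t\ge4^{-k_0}$ on $\mathsf K$. For $z=(t_*,x_*)\in\mathsf K$ and $k\ge k_0$, put
\[
t_k=t_*-4^{-k},\qquad[v]_k=\Big(\E\int e^{-2^k|x-x_*|}|v|^q\,dx\Big)^{1/q}.
\]
We construct $\cF_{t_k}$-measurable constants $c_k$, starting from $c_{k_0}=0$. By Lemma \ref{energy}(i), $[U(t_{k_0})]_{k_0}\lesssim1$.

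On $[t_k,t_*]$, write $U-c_k=u+u_1$, where $u$ has no sources and $u_1(t_k)=0$. Parabolic rescaling maps this interval to $[0,1]$ and $t_{k+1}$ to $3/4$, and it preserves $\lambda$ and $\Lambda$. Lemma \ref{energy}(i) therefore gives
\[
[u_1(t)]_k^q\lesssim2^{-k(q-2)},\qquad[u(t)]_k\lesssim[U(t_k)-c_k]_k\qquad(t_k\le t\le t_*).
\]
Lemma \ref{decay}, applied to $u$, provides $c_{k+1}=c_k+c$ such that
\[
[U(t_{k+1})-c_{k+1}]_{k+1}\le2^{-N/q}[U(t_k)-c_k]_k+C2^{-k(q-2)/q}.
\]
Since $q-2>N$, iteration gives $[U(t)-c_k]_k^q\lesssim2^{-kN}$ for $t_k\le t\le t_*$. In particular,
\begin{equation}\label{camp}
\E\fint_{B(x_*,2^{1-k})}|U(t)-c_k|^q\,dx\lesssim2^{-k(2n+6)},\qquad t_k\le t\le t_* .
\end{equation}

Let $U_k(z)$ be the average of $U(t_*)$ on $B(x_*,2^{-k})$. Suppose that $z'=(t',x')$ satisfies $t_k\le t'\le t_*$ and $|x'-x_*|\le2^{-k}$. By \eqref{camp}, both $U_k(z')$ and $U_{k+1}(z')$ are within $C2^{-k(2n+6)/q}$ of $c_k$ in $L^q(\Omega)$. Thus $U_k(z)$ converges in $L^q(\Omega)$ to some $\tilde U(z)$, and
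\[
\E|\tilde U(z)|^q\lesssim1,\qquad\E|\tilde U(z)-\tilde U(z')|^q\lesssim|z-z'|^{n+3}\qquad(z,z'\in\mathsf K).
\]
By Lebesgue differentiation, $\tilde U=U$ almost everywhere. Kolmogorov's criterion in $\R^{1+n}$ \cite[Thm.~I.2.1]{RY} gives the $q$-th moment bound in $C^\alpha(\mathsf K)$ for every $\alpha<2/q$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{max}}

Test the equation against $\eta_t(x-\cdot)$, and note that $\partial_t\eta_t=-\frac1{2t}\div(y\eta_t)$. The expression to be estimated equals $\int_0^t\eta_s*\vartheta\,dW$ plus finitely many terms of the form
\[
\pi_t=\int_0^t\zeta_s*h(s)\,\frac{ds}{\sqrt s},\qquad\zeta_s=s^{-n/2}\zeta(\cdot/\sqrt s).
\]
Here $h$ is a component of $1_{s\le\sigma}J$ or of $1_{s\le\sigma}\nabla u$, and $\zeta$ is $\partial_j\eta$ or $-y_j\eta/2$. In both cases $\zeta$ is odd. The stochastic integral is estimated by BDG for each $x$. We estimate $\sup_t|\pi_t|$ path by path.

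For a test function $\varphi$, Fubini's theorem and the Cauchy--Schwarz inequality give
\[
|\langle\pi_\infty,\varphi\rangle|\le\int\cB h(x)\Big(\int_0^\infty\sup_{B(x,2\sqrt s)}|\zeta_s*\varphi|^2\frac{ds}s\Big)^{1/2}dx .
\]
By Sobolev embedding on balls, the last factor is dominated by the conical square functions of $\varphi$ associated with the kernels $\partial^\alpha\zeta$, $|\alpha|\le n$. These kernels have mean zero, so the square functions are bounded on $L^{q'}$. Hence $\|\pi_\infty\|_{L^q}\lesssim\|\cB h\|_{L^q}$.

For the supremum, we argue as in Cotlar's inequality and write
\[
\pi_\infty-\pi_t-\eta_t*\pi_\infty=\int_t^\infty(\zeta_s-\eta_t*\zeta_s)*h\,\frac{ds}{\sqrt s}-\int_0^t(\eta_t*\zeta_s)*h\,\frac{ds}{\sqrt s}.
\]
In both integrals, the kernel is at most
\[
C\Big(\frac{s\wedge t}{s\vee t}\Big)^{1/2}(s\vee t)^{-n/2}1_{B(0,4\sqrt{s\vee t})}.
\]
With $\bar h(s,x)=\fint_{B(x,2\sqrt s)}|h(s)|$, the Cauchy--Schwarz inequality in $s$ gives
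\[
\sup_t|\pi_t|\lesssim M\pi_\infty+\Big(\int_0^\infty(M\bar h(s))^2\,ds\Big)^{1/2}.
\]
The Fefferman--Stein vector-valued maximal inequality completes the proof. \qed

\end{document}
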